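\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newenvironment{defin}{\medskip\noindent{\sc Definition}.}{\medskip}
\newenvironment{remk}{\medskip\noindent{\sc Remark}.}{\medskip}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Id}{{\rm Id}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Rc}{\mathcal R}

\begin{document}
\title{The optimal regularity of the irrational boundaries of instability zones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how regular an irrational boundary of an instability zone of a $C^\infty$ symplectic twist map can be:
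\begin{enumerate}
\item[$\bullet$] there are such maps, arbitrarily close to an integrable one, with a $C^2$ irrational invariant curve that bounds two instability zones;
\item[$\bullet$] an irrational invariant curve of class $C^{2+\alpha}$, $\alpha>0$, is never such a boundary: whatever its rotation number, KAM curves accumulate on it from both sides.
\end{enumerate}
\end{abstract}

\tableofcontents

\section{Introduction}

The essential invariant curves of a symplectic twist map\footnote{See subsection \ref{ssnot} for the definitions.} cut the annulus into invariant pieces. G.~D.~Birkhoff proved that these curves are Lipschitz graphs, and he singled out the pieces inside which orbits can drift (see \cite{Bi1,Bi2}).

\begin{defin}
An {\em instability zone} is a connected component of the complement of the union of the essential invariant curves that is itself an essential annulus.
\end{defin}

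Birkhoff's example of a boundary of such a zone is a separatrix. M.~Herman showed in \cite{He83} that this is exceptional: for a generic map, every invariant curve has an irrational rotation number. Little is known about these irrational boundaries.
\begin{enumerate}
\item They can be irregular. In \cite{Ar14}, M.-C.~Arnaud built a non-differentiable one for a $C^2$ twist map. She also proved that a $C^1$ perturbation turns any irrational invariant curve into a boundary. A.~Avila and B.~Fayad \cite{AF} then obtained a non-differentiable boundary with minimal dynamics for a $C^1$ map. Recently, L.~Wang \cite{Wa} found a non-differentiable irrational invariant curve for a $C^\infty$ map.
\item For a $C^\infty$ map, they cannot be both $C^\infty$ and Diophantine. This follows from the Herman--Yoccoz theorem and KAM theory; B.~Fayad and R.~Krikorian \cite{FK} proved the accumulation by invariant curves even without twist.
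\end{enumerate}
These results say nothing about regular curves with a Liouville rotation number. The following problem is the first open question listed at the end of the introductory discussion in \cite{Ar14}.

\medskip\noindent{\bf Question} (Arnaud). {\sl Can a twist map of class $C^k$, $k\geq2$, have an irrational boundary of instability zone of class $C^1$, $C^2$, or better?}\medskip

A.~Katok and R.~Krikorian \cite{KK} asked in addition whether an irrational invariant curve of a smooth twist map can be isolated. We answer both questions for $C^\infty$ maps, and the threshold is exactly $C^2$.

\begin{thm}\label{T1}
Let $\Gamma_0$ be a $C^\infty$ irrational invariant curve of a $C^\infty$ symplectic twist map $f_0$, for example of $(x,y)\mapsto(x+y,y)$. Every $C^\infty$ neighborhood of $f_0$ contains a $C^\infty$ symplectic twist map that has an invariant curve $\Gamma$ such that:
\begin{enumerate}
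\item[$\bullet$] $\Gamma$ is a $C^2$ graph, as close to $\Gamma_0$ as we wish in the $C^2$ topology;
\item[$\bullet$] the rotation number of $\Gamma$ is irrational;
\item[$\bullet$] some neighborhood of $\Gamma$ meets no other invariant curve, so that $\Gamma$ is the common boundary of two instability zones.
\end{enumerate}
\end{thm}

\begin{thm}\label{T2}
Let $\Gamma$ be an irrational invariant curve of a $C^\infty$ symplectic twist map. Assume that $\Gamma$ is a $C^{2+\alpha}$ graph for some $\alpha>0$. Then:
\begin{enumerate}
\item[$\bullet$] $\Gamma$ is the uniform limit of KAM curves lying strictly above it, and of KAM curves lying strictly below it;
\item[$\bullet$] consequently, $\Gamma$ bounds no instability zone.
\end{enumerate}
\end{thm}

\begin{remk}
1) By Denjoy's theorem, the dynamics on the curve of theorem \ref{T1} is minimal.\\
2) Theorem \ref{T2} has no arithmetic hypothesis and no hypothesis of closeness to an integrable map. The invariant measure of $\Gamma$ may be singular.\\
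3) With Herman's genericity result, theorem \ref{T2} shows that for a generic $C^\infty$ twist map {\em no} boundary of an instability zone is $C^{2+\alpha}$. This answers in part the question of \cite{Ar14} on typical boundaries.
\end{remk}

Let us explain the exponent $2$. Suppose that an orbit on the curve advances by steps of length $\mu$ during $1/\mu$ iterates. A wave of height $\mu^2$ and wavelength $\mu$ on the curve then changes the return map by a definite amount, and such a wave has size one in the $C^2$ norm. It can nevertheless be created, and later erased, by $C^\infty$-small perturbations of the map, made where the steps are long. This is the mechanism of theorem \ref{T1}. On a $C^{2+\alpha}$ curve the waves are smaller by a factor $\mu^\alpha$. Interpolating this gain against the smoothness of the map gives theorem \ref{T2}.

Several tools come from earlier work. Approximation through rational rotation numbers goes back to \cite{AK}. The transition map along a connection is Mather's invariant (see \cite{Yo95}); its role in the accumulation of a hyperbolic separatrix by invariant curves is studied in \cite{KK,KW}. Destroying curves with narrow focusing bumps is an idea of \cite{He83}, and we combine it with the second variation, as in \cite{MP,Ar09}. Renormalization of twist maps by commuting pairs is due to R.~MacKay \cite{Mac}.

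The following problems are not solved here.

\medskip\noindent{\bf Questions.} {\sl 1) Can a real-analytic twist map have a $C^2$ irrational boundary?\\
2) What is the threshold for maps of class $C^k$, $k$ finite?\\
3) Is the rotation number of a typical boundary Diophantine?}

\subsection{Structure of the article}

Section \ref{S2} contains an estimate used in both proofs. In section \ref{S3} we study rational curves that contain segments of periodic points, and we find some that are isolated. Theorem \ref{T1} is proved in section \ref{S4}. Theorem \ref{T2} is proved in section \ref{S5}, which does not use sections \ref{S3} and \ref{S4}.

\subsection{Notations and definitions}\label{ssnot}

\noindent$\bullet$ $\T=\R/\Z$ and $\A=\T\times\R$, with area form $dx\wedge dy$ and first projection $\pi$.

\noindent$\bullet$ Maps of $\A$ and of $\T$ are identified with chosen lifts, and $T(x,y)=(x+1,y)$.

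\noindent$\bullet$ $\osc=\sup-\inf$, and $a\asymp b$ means that $a/b$ lies between two positive constants.

\begin{defin}
A {\em (symplectic) twist map} is an area-preserving $C^\infty$ diffeomorphism $f$ of $\A$, isotopic to the identity, such that every map $y\mapsto\pi f(x,y)$ is an increasing diffeomorphism of $\R$.
\end{defin}

Invariant curves are always essential. Such a curve $\Gamma$ is the graph of a function $\gamma$, and $g(x)=\pi f(x,\gamma(x))$ is the {\em induced map}. We call $(f,\Gamma)$ a {\em pair}. A {\em KAM curve} is a $C^\infty$ invariant curve whose induced map is $C^\infty$ conjugate to a Diophantine rotation. Perturbations of $f$ are supported in a fixed compact annulus, and {\em small} refers to the $C^\infty$ topology.

\subsection{Some known results}

\begin{enumerate}
\item[(A)] (Birkhoff; see \cite{He83}, \cite[section 2]{Ar15}.) Invariant curves are Lipschitz graphs. If $f_k\to f$ in $C^1$, any sequence of invariant curves of the $f_k$ that meet a fixed compact set has a subsequence converging uniformly to an invariant curve of $f$. An irrational invariant curve is disjoint from all the others.
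\item[(B)] (\cite{He79,Yo84}.) A $C^\infty$ circle diffeomorphism with a Diophantine rotation number is $C^\infty$ conjugate to a rotation.
\item[(C)] (\cite{DY}.) Let $g$ be a $C^2$ circle diffeomorphism with an irrational rotation number. A finite positive measure $\nu$ such that $\int(\varphi\circ g)\,g'\,d\nu=\int\varphi\,d\nu$ for all continuous $\varphi$ is a multiple of Lebesgue measure.
\item[(D)] (\cite{Mo}, \cite[chapter IV]{He83}.) Let $\varrho'>0$ and let $\varrho(J_0)$ be of constant type. Consider a $C^\infty$ map that is close enough to $(\theta,J)\mapsto(\theta+\varrho(J),J)$ on an annulus around $J=J_0$, and such that every essential curve meets its image. It has a $C^\infty$ invariant curve close to $J=J_0$, on which it is $C^\infty$ conjugate to the rotation by $\varrho(J_0)$.
\end{enumerate}

\section{The dynamics near a $C^2$ invariant curve}\label{S2}

Let $\Gamma$ be a $C^2$ invariant curve. We use the height $\eta=y-\gamma(x)$ as a coordinate. Since area is preserved,
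\begin{equation}\label{E1}
f(x,\eta)=\Big(g(x)+b(x)\eta+O(\eta^2),\ \frac{\eta}{g'(x)}+O(\eta^2)\Big),\qquad b>0 .
\end{equation}
A family of maps of this form is {\em bounded} if $g'$, $1/g'$, $g''$, $b$, $1/b$, $b'$ and the constants in the remainders are uniformly bounded. For example, a sequence of pairs converging to a pair in $C^2\times C^2$ is bounded. For fixed $q\neq0$, the $q$-th iterates of a bounded family have the same form and are bounded, with $b$ of the sign of $q$. We allow such families below.

Given an interval $[x_0,x_0+\delta_0]$ and a number $A>0$, we write $[x_j,x_j+\delta_j]$ for the $j$-th image of the interval under $g$, and
$$\phi_j(u)=\frac{g^j(x_0+\delta_0u)-x_j}{\delta_j},\qquad \tau_j=\frac{A\,b(x_j)}{\delta_j\delta_{j+1}},\qquad s_j=\sum_{0\leq i<j}\tau_i .$$
The {\em $j$-th chart} $(\Theta,J)$ is defined by $x=x_j+\delta_j\Theta$, $\eta=AJ/\delta_j$.

\begin{lem}\label{Lshear}
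Given a bounded family and $L\geq1$, there are $L'$, $C$ and $\eps_0>0$ with the following property. Assume that $\eps\leq\eps_0$, that $|s_n|\leq L$, and that
$$\delta_j\leq\eps,\qquad\|\phi_j-\Id\|_{C^2([-L',L'])}\leq\eps\qquad(0\leq j\leq n).$$
Let $(\Theta_j,J_j)$ be the $j$-th point of an orbit, read in the $j$-th chart, with $(\Theta_0,J_0)\in[-L,L]^2$. Then for $j\leq n$:
$$|\Theta_j-\Theta_0-s_jJ_0|\leq C\eps,\qquad |J_j-J_0|\leq C\eps|J_0| .$$
\end{lem}

\begin{proof}
Take $L'=3L^2+2$. Put $u_j=\phi_j^{-1}(\Theta_j)$ and $V_j=J_j\,\phi_j'(u_j)$. As long as $|u_j|\leq L'-1$ and $|V_j|\leq2L$, the $j$-th point has abscissa $x_j+O(\delta_j)$ and height $O(|\tau_j|\delta_j)$. Then (\ref{E1}) gives
$$\Theta_{j+1}=\phi_{j+1}(u_j)+\tau_jJ_j(1+O(\eps)),\qquad J_{j+1}=J_j\frac{\phi_j'(u_j)}{\phi_{j+1}'(u_j)}(1+O(\eps|\tau_j|)).$$
Because $|\phi_{j+1}''|\leq\eps$, we deduce
$$u_{j+1}=u_j+\tau_jV_j(1+O(\eps)),\qquad V_{j+1}=V_j(1+O(\eps|\tau_j|)).$$
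As $\sum|\tau_j|\leq L$, the bounds on $u_j$ and $V_j$ persist when $\eps_0$ is small, and summation gives the result.
\end{proof}

\section{Rational curves with plateaus}\label{S3}

\subsection{Plateau diffeomorphisms}

\begin{defin}
Let $p$ and $q\geq1$ be coprime. A $C^\infty$ circle diffeomorphism $g$ is a {\em plateau diffeomorphism of type $p/q$} if $G=g^q-p$ satisfies $G\geq\Id$ and its fixed set in $\T$ consists of $q$ disjoint non-trivial segments. These are the {\em plateaus}, and the complementary intervals are the {\em gaps}. A {\em plateau pair} is a pair whose curve is $C^\infty$ and whose induced map is a plateau diffeomorphism. We then write $F=T^{-p}f^q$.
\end{defin}

The plateaus form one orbit of $g$, and so do the gaps. The function $G-\Id$ is flat at every point of a plateau.

Let $I=[a,G(a)]$ be a fundamental interval in a gap. Since $\sum_j|G^j(I)|\leq1$, the limits
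$$\lambda_\pm(x)=\lim_{n\to+\infty}\log\frac{DG^{\pm n}(x)}{DG^{\pm n}(a)}$$
exist, uniformly on compact subsets of the gap. Their difference is $G$-invariant, because $DG=1$ at both ends. We define
$$\Delta(g)=\osc_I(\lambda_+-\lambda_-).$$
This number does not depend on $I$ and is invariant under smooth conjugacy. It is continuous under $C^1$ convergence of perturbations supported in a fixed compact subset of the gaps.

\begin{lem}\label{Ldense}
A $C^\infty$ circle diffeomorphism $g$ with an irrational rotation number is a $C^\infty$ limit of plateau diffeomorphisms with $\Delta>0$.
\end{lem}

\begin{proof}
There are arbitrarily small $t$ for which $g+t$ has a Diophantine rotation number. By (B), it is then enough to approximate a rational rotation $p/q$. Compose it with the time-one map of a small $1/q$-periodic vector field $v\geq0$ that vanishes on exactly one segment per period. We get a plateau diffeomorphism.

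If $\Delta=0$, compose on the right with a diffeomorphism $\psi\neq\Id$, close to the identity and supported inside $I$. On $I$, the function $\lambda_+-\lambda_-$ becomes $\lambda_+\circ\psi+\log\psi'-\lambda_+$. This is not constant, since $\psi$ does not preserve the measure $e^{\lambda_+}dx$.
\end{proof}

\begin{lem}\label{Luniq}
Let $(f,\Gamma)$ be a plateau pair. An invariant curve that contains the arc of $\Gamma$ over a fundamental interval of a gap is equal to $\Gamma$.
\end{lem}

\begin{proof}
Such a curve coincides with $\Gamma$ over all the gaps. Suppose that it is strictly above $\Gamma$ over a maximal interval $]x_1,x_2[$, which lies in a plateau. The region between the two curves over $]x_1,x_2[$ is $F$-invariant. By the twist condition and induction, a point $z$ above $\Gamma$ satisfies $\pi f^j(z)>g^j(\pi z)$ for all $j\geq1$. So $F$ pushes every vertical segment of the region strictly to the right, which contradicts the preservation of area. The case of a curve below $\Gamma$ is symmetric.
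\end{proof}

\subsection{An obstruction to the existence of nearby curves}

Let $g$ be a plateau diffeomorphism of type $p/q$ with $\Delta(g)>0$. Fix $a^-<a<a^+$ in three consecutive gaps. If $g_k\to g$, we put $G_k=g_k^q-p$ and $I_k=[a,G_k(a)]$. Consider the sum of the numbers $|G_k^j(I_k)|^{-2}$ over the $j\geq0$ such that $G_k^j(a)\leq a^+$, and their sum over the $j\leq0$ such that $G_k^j(a)\geq a^-$. We denote by $\Sigma_k\in\,]0,+\infty]$ the smaller of the two.

\begin{prop}\label{Pobs}
Let $(f_k,\Gamma_k)$ be a bounded family of pairs whose induced maps $g_k$ converge to $g$ in $C^2$. Let $C_k$ be an invariant curve of $f_k$ whose height $w_k$ above $\Gamma_k$ tends uniformly to $0$. Then
$$\max_{I_k}|w_k|=O(1/\Sigma_k).$$
In particular, if the $(f_k,\Gamma_k)$ are plateau pairs of type $p/q$, then $C_k=\Gamma_k$ for large $k$.
\end{prop}

\begin{proof}
Put $A_k=\max_{I_k}|w_k|$ and $F_k=T^{-p}f_k^q$. Assume that $A_k>0$ and $A_k\Sigma_k\to\infty$ along a subsequence. We choose successively $S$ large, $\rho$ small, $m$ large and $k$ large. The constants $c$ and $C$ depend on none of these.

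Let $U$ be the $\rho$-neighborhood of the plateau between $a$ and $a^+$. By flatness, $\|G_k-\Id\|_{C^2}\leq\rho^2$ on the $2\rho$-neighborhood of this plateau, and we may assume $G_k^m(I_k)\subset U$. We use the charts of section \ref{S2} for the map $F_k$, the interval $G_k^m(I_k)$ and $A=A_k$.

In the forward sum, the terms with $j<m$ or with $G_k^j(I_k)\not\subset U$ have a total that is bounded as $k\to\infty$. Since $A_k\to0$, there is a first $n$ with $s_n\geq S$, and it is reached before the intervals leave $U$. Consecutive $\tau_j$ are comparable and $\tau_0\to0$, so $s_n\leq CS$. Our intervals are consecutive fundamental intervals, with lengths at most $\rho^2$ and consecutive ratios $1+O(\rho^2)$. Summing $G_k''/G_k'$ along orbits, we see that lemma \ref{Lshear} applies with $L=CS$ and $\eps=O_S(\rho^2)$.

Let $z$ be the point of $C_k$ over $x\in I_k$. By (\ref{E1}), the coordinates of $F_k^m(z)$ in the initial chart are, up to $o(1)$ as $k\to\infty$, some $\Theta\in[0,1]$ and
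$$J_k(x)=\frac{w_k(x)}{A_k}\cdot\frac{|G^m(I)|}{DG^m(x)} .$$
By bounded distortion, $c\leq\max|J_k|\leq C$.

Let $z_0$ be the point of $C_k$ over $a$. Then $z$ lies between $z_0$ and $F_k^2(z_0)$ on $C_k$, and iteration preserves this order. The coordinates of $F_k^{m+2}(z_0)$ are $(2,J_k(a))+O(\rho^2)+o(1)$. Lemma \ref{Lshear}, applied to the three points, gives $s_n|J_k(x)-J_k(a)|\leq3$. Hence $\osc J_k\leq6/S$. For $S$ large, $w_k$ therefore does not vanish on $I_k$, and
$$\osc_{I_k}\big(\log|w_k|-\log DG^m\big)\leq C/S .$$
The same argument for $F_k^{-1}$ gives the same inequality with $DG^{-m}$. We subtract, let $k\to\infty$ and then let $m\to\infty$. We get $\Delta(g)\leq C/S$, which is false for large $S$.

If $g_k$ is a plateau diffeomorphism of type $p/q$, it has a plateau near each plateau of $g$. Then $\Sigma_k=\infty$, so $w_k=0$ on $I_k$, and lemma \ref{Luniq} applies.
\end{proof}

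Together with (A), this gives:

\begin{cor}\label{Cstab}
Let $(f,\Gamma)$ be a plateau pair with $\Delta>0$.
\begin{enumerate}
\item Some compact neighborhood $W$ of $\Gamma$ contains no other invariant curve.
\item Let $W$ be any such neighborhood, and let $(f',\Gamma')$ be a plateau pair of the same type, close enough to $(f,\Gamma)$ in $C^2\times C^2$. Then $\Gamma'$ is the only invariant curve of $f'$ contained in $W$.
\end{enumerate}
\end{cor}

\subsection{A model with only one invariant curve}

With a circle diffeomorphism $N$ we associate the twist map
$$\Mc_N(t,J)=\Big(N(t)+\frac J{N'(t)},\ \frac J{N'(t)}\Big).$$
Its generating function is $\frac12(t'-N(t))^2$. It induces $N$ on the zero section.

\begin{prop}\label{Pmodel}
Let $N_0$ be a plateau diffeomorphism with $\Delta>0$. There are plateau diffeomorphisms $N$ with $\Delta(N)>0$, arbitrarily $C^2$-close to $N_0$, such that the zero section is the only invariant curve of $\Mc_N$.
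\end{prop}

\begin{proof}
{\em Compactness.} If the graph of $w$ is invariant under $\Mc_N$, with induced map $h$, then
$$h=N+w/N',\qquad N\circ h^{-1}=\Id-w,\qquad w=N'\cdot(w\circ h).$$
The second equality gives $\osc w\leq1$. As $N_0'\not\equiv1$, the third one bounds $|w|$, uniformly for $N$ in a $C^2$ neighborhood $\mathcal V$ of $N_0$. Since $h$ and $h^{-1}$ are increasing, the functions $w$ are then equi-Lipschitz.

The maps $\Mc_N$, $N\in\mathcal V$, form a bounded family. By proposition \ref{Pobs} we can shrink $\mathcal V$ so that $\max|w|$ is bounded below whenever $w\not\equiv0$ and $N\in\mathcal V$ is a plateau diffeomorphism of the type of $N_0$. Hence, if such diffeomorphisms converge in $C^1$ to one of them, any non-zero invariant graphs subconverge to a non-zero invariant graph.

\smallskip
{\em The second variation.} For an orbit $(t_j,J_j)$ and a finitely supported sequence $\xi$, the Hessian of the action is
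$$Q(\xi)=\sum_j\Big[(\xi_{j+1}-N'(t_j)\xi_j)^2-J_{j+1}N''(t_j)\xi_j^2\Big].$$
On an invariant curve, $h$ is bi-Lipschitz. For almost every $t_0$, the sequence $\zeta_j=Dh^j(t_0)>0$ solves the Jacobi equation, and summation by parts gives
\begin{equation}\label{E2}
Q\big((\zeta_j\chi_j)_j\big)=\sum_jN'(t_j)\,\zeta_j\zeta_{j+1}\,(\chi_{j+1}-\chi_j)^2 .
\end{equation}
So $Q\geq0$ for these orbits and, by continuity, for all the orbits of the curve.

We claim that for every interval $I'$ and every $\kappa>0$ there are $t_0\in I'$ and $\xi$ with $\xi_0=1$ and $Q(\xi)<\kappa$. Indeed $\int_{I'}Dh^j\leq1$, so for each $n\geq1$ we can choose $t_0$ with $\sum_{|j|\leq n}\zeta_j\leq3n/|I'|$. Then $\zeta_j\leq6/|I'|$ for at least half of the indices in $[0,n[$, and at least half of those in $[-n,0[$. Let $\chi_j$ go from $\chi_0=1$ to $\chi_{\pm n}=0$ by equal jumps at these indices. Since $\zeta_{j+1}\leq C\zeta_j$, the sum (\ref{E2}) is $O(1/n)$.

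\smallskip
{\em The perturbation.} Let $I$ be a segment in a gap whose interior contains a fundamental interval. Choose smooth functions $U_k$ supported in $]0,1[$ with $-1\leq U_k''\leq1/k$ and $U_k''(1/2)=-1$. For instance, let $U_k''$ be a narrow negative bump balanced by two symmetric wide positive ones. Put
$$u_k(t)=k^{-2}\sum_iU_k(kt-i),$$
where the sum is over the $i$ with $[i/k,(i+1)/k]\subset I$, and extend $u_k$ periodically. Fix a small $\eps>0$ and let $N_k=N_0+\eps u_k$. Then $N_k\to N_0$ in $C^1$. For large $k$, the map $N_k$ is a plateau diffeomorphism in $\mathcal V$, with $\Delta>0$ and $\|N_k-N_0\|_{C^2}\leq\eps$.

Suppose that non-zero invariant graphs $w_k$ of $\Mc_{N_k}$ converge to $w$, and that $w<0$ somewhere in $I$. On a subinterval $I'\subset I$ we have $w\circ h\leq-c<0$. Take $t_0$ in the interior of $I'$ and $\xi$ as in the claim, with $Q(\xi)<\eps c$. Choose $t_0^k\to t_0$ with $u_k''(t_0^k)=-1$. The orbit of $(t_0^k,w_k(t_0^k))$ stays in $\{J<0\}$, and it converges to the orbit of $(t_0,w(t_0))$. Its second variation is
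$$Q(\xi)+o(1)+\eps\sum_j|J^k_{j+1}|\,u_k''(t_j^k)\,\xi_j^2\ \leq\ Q(\xi)-\eps c+o(1).$$
This is negative for large $k$, a contradiction.

By lemma \ref{Luniq}, a non-zero invariant graph cannot vanish identically on $I$. So for large $k$, every non-zero invariant graph of $\Mc_{N_k}$ is positive somewhere in $I$. Fix such a $k$ and put $\tilde N=N_k$. Repeat the argument with $\tilde N-\eps u_l$, $l\to\infty$. With this sign, it shows that no limit of non-zero invariant graphs can be positive somewhere in $I$. For large $l$, there is therefore no non-zero invariant graph at all.
\end{proof}

\section{Construction of the example: proof of theorem \ref{T1}}\label{S4}

Let $(f,\Gamma)$ be a plateau pair of type $p/q$, and let $\Pi$ be a plateau. We only use perturbations $f\circ\Psi$, with $\Psi$ symplectic and supported near the arc of $\Gamma$ over $\Pi$. The other $q-1$ plateaus are disjoint from $\Pi$, so near this arc $F$ is replaced by $F\circ\Psi$.

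\subsection{An autonomous normal form}

\begin{lem}\label{Lnf}
After an arbitrarily small perturbation that keeps $\Gamma$ invariant and keeps the plateaus, there are symplectic coordinates $(x,y)$ near the arc over $\Pi$ with the following properties. The curve is $\Gamma=\{y=0\}$, oriented by $x$, and $F$ is the time-one map of
$$H(x,y)=\tfrac12y^2+v(x)y ,$$
where $v\geq0$ vanishes exactly on $\Pi$.
\end{lem}

We say that such a pair is {\em prepared}.

\begin{proof}
We use an interpolating Hamiltonian, as in \cite{MM}. In the coordinates $(x,\eta)$, write $F$ as $x'=x+\partial_{\eta'}\sigma$, $\eta=\eta'+\partial_x\sigma$. For $x\in\Pi$ we have $\sigma(x,\eta')=\frac12b(x)\eta'^2+O(\eta'^3)$, with $b>0$.

The time-one map of a Hamiltonian $H_0=O(\eta^2)$ has generating function $H_0+O(\eta^3)$. Adding $e(x)\eta^k$ to $H_0$, with $k\geq3$, changes this function by $e(x)\eta^k+O(\eta^{k+1})$. By induction and Borel's lemma, there is $H_0=\frac12b\eta^2+O(\eta^3)$ whose time-one map has the same infinite jet as $F$ along the arc. Write $H_0=\frac12y^2$, where $y=\sqrt b\,\eta+O(\eta^2)$, and complete $y$ to symplectic coordinates.

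Choose any smooth $v\geq0$ vanishing exactly on $\Pi$. The time-one map of $H$ still has the jet of $F$ along the arc. We glue the two generating functions with a cutoff in the $\rho$-neighborhood of the arc. By flatness, the perturbation tends to $0$ with $\rho$. It preserves $\Gamma$, and the new $G-\Id$ is a convex combination of two non-negative functions that vanish, near $\Pi$, only on $\Pi$.
\end{proof}

From now on we may change $v$ by a small function supported near $\Pi$. We cut off the change of $H$ outside a fixed neighborhood of $\{y=0\}$, and this gives a small perturbation of $f$ that preserves $\Gamma$.

\subsection{The transition map and the opening of a plateau}\label{ssopen}

If $v(c)>0$, the {\em time-energy chart at $c$} is given by $E=H$ and
\begin{equation}\label{E3}
t=\tau(x,E)=\int_c^x\frac{d\xi}{\sqrt{v(\xi)^2+2E}},\qquad y=\sqrt{v(x)^2+2E}-v(x).
\end{equation}
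It is symplectic, and in it $F(t,E)=(t+1,E)$. This relation extends the chart along the gap that contains $c$.

Choose $c_-$ on the left of $\Pi$ and $c_+$ on its right. The group generated by $f$ and $T$ permutes transitively the plateaus of the lift, and the stabilizer of $\Pi$ is generated by $F$. Let $B=T^{-r}f^s$, with $0\leq s<q$, send the plateau that follows $\Pi$ to $\Pi$. Then $F$ and $B$ generate the group, and $B$ maps the gap of $c_+$ to the gap of $c_-$. Read in the charts at $c_+$ and $c_-$, it is a symplectic germ along $\T\times\{0\}$:
\begin{equation}\label{E4}
K(t,E)=\Big(M(t)+O(E),\ \frac E{M'(t)}+O(E^2)\Big).
\end{equation}
The circle diffeomorphism $M$ is the {\em transition map}. We record two facts.
\begin{enumerate}
\item[$\bullet$] $K$ is computed along orbits that travel through the gap from $c_+$ to $c_-$. A perturbation supported between $c_-$ and $c_+$ does not affect it.
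\item[$\bullet$] $\Delta=\osc\log M'$. Indeed $DG^n=(v\circ G^n)/v$ for orbits near $\Pi$, and $\log v$ has small oscillation on the fundamental intervals close to $\Pi$. So, up to constants, $\lambda_-=\log Dt$ and $\lambda_+=\log D(M\circ t)$ on the gap of $c_+$.
\end{enumerate}

Assume now that the zero set of $v$ in $[c,c']$ is an interior segment of length $\Lambda$. To {\em open} this segment means to replace $v$ by $v_\mu=v+\mu\chi$, with $\mu>0$ small. Here $\chi\geq0$ is a fixed function, equal to $1$ near the segment and supported close to it, so that $v_\mu\geq\mu$ on $[c,c']$. Orbits with $E=O(\mu^3)$ now go from $c$ to $c'$, and the change of charts is
\begin{equation}\label{E5}
(t,E)\mapsto(t-Z_\mu(E),E),\qquad Z_\mu(E)=\int_c^{c'}\frac{dx}{\sqrt{v_\mu^2+2E}} .
\end{equation}
As $\mu\to0$, we have $Z_\mu(0)\to+\infty$ and
\begin{equation}\label{E6}
z_\mu(J):=Z_\mu(0)-Z_\mu(\mu^3J/\Lambda)\longrightarrow J\qquad\text{in }C^\infty_{\rm loc}(\R).
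\end{equation}
Indeed, $\mu^3\int v_\mu^{-3}\to\Lambda$ by dominated convergence, and for $r\geq2$ the $r$-th derivative of $z_\mu$ is $O(\mu^{r-1})$.

\subsection{Changing the transition map}

This is the only step in which the curve moves.

\begin{prop}\label{Pwave}
Every plateau pair is a limit, in $C^\infty\times C^2$, of prepared plateau pairs of the same type whose transition map is, up to an additive constant, a diffeomorphism $N$ as in the conclusion of proposition \ref{Pmodel}.
\end{prop}

\begin{proof}
We prepare the pair and call $M$ its transition map. We add to $v$ a small bump in the middle of $\Pi$, so that $v$ vanishes on two segments $\Pi_1<\Pi_2$, and we choose $c_0$ between them.

Let $t^*$ be such that $M+t^*$ has an irrational rotation number. By lemma \ref{Ldense} and proposition \ref{Pmodel}, there is a suitable $N$ of the form
$$N=t^*+(\Id+\psi)\circ M,$$
with $\eps=\|\psi\|_{C^2}$ as small as we wish. Below, $\mu$ is chosen small after $\psi$, and $C$ depends on neither.

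\smallskip
{\em The wave.} We open $\Pi_1$, with $c=c_-$ and $c'=c_0$. We define the $1$-periodic function
$$e=\frac{\mu^3}{\Lambda}\,z_\mu^{-1}\circ(\psi+\kappa),$$
where $\kappa\in[-\eps,\eps]$ is chosen so that $\int_0^1e=0$. By (\ref{E6}), $\|e\|_{C^2}\leq C\eps\mu^3$, and $e\to0$ in $C^\infty$ as $\mu\to0$. By (\ref{E5}), the graph of $e$ in the chart at $c_-$ reads, in the chart at $c_0$,
\begin{equation}\label{E7}
t\mapsto\big(t+\psi(t)+\kappa-Z_\mu(0),\ e(t)\big).
\end{equation}
This is the graph of a small periodic function $\tilde e$. Its mean is $\int_0^1e\,(1+\psi')=0$, because $e$ is a function of $\psi$.

\smallskip
{\em Creating and erasing the wave.} Let $\zeta$ be a smooth function equal to $0$ for $t\leq2$ and to $1$ for $t\geq3$. The function $d(t)=(\zeta(t+1)-\zeta(t))e(t)$ has compact support, and its integral is $\int_0^1e=0$. So, in the chart at $c_-$, the map $(t,E)\mapsto(t,E+d(t))$ agrees near $E=0$ with a small compactly supported Hamiltonian diffeomorphism $\Psi$. We take the support of $\chi$ beyond $t=5$. The graph of $\zeta e$ is invariant under $F\circ\Psi$. In the same way, a small perturbation in the chart at $c_0$ makes the graph of $(1-\zeta)\tilde e$ invariant.

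We obtain a smooth arc that is invariant under the new $F$ and coincides with $\Gamma$ at both ends. With its first $q-1$ images and the rest of $\Gamma$, it forms an invariant curve of the new map. The only fixed points left on the arc are those of $\Pi_2$, and nothing has changed near $\Pi_2$. So we have a prepared plateau pair of type $p/q$. By (\ref{E7}), its transition map is $(\Id+\psi)\circ M$ up to a constant.

\smallskip
{\em The $C^2$ estimate.} Near the supports of the last two perturbations, the arc tends to $\Gamma$ in $C^\infty$ as $\mu\to0$. Between them it is given by (\ref{E3}), with $V=v_\mu(x)\geq\mu$ in place of $v$ and $E=e(t)$. For $|E|\leq\mu^3$ we have
$$|\tau_x|\leq\frac CV,\quad|\tau_{xx}|\leq\frac C{V^2},\quad|\tau_{xE}|\leq\frac C{V^3},\quad|\tau_E|\leq\frac C{\mu^3},\quad|\tau_{EE}|\leq\frac C{\mu^5}.$$
Since $|\tau_Ee'|\leq C\eps\leq\frac12$, the equation $t=\tau(x,e(t))$ defines a function $t(x)$, and
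\begin{align*}
(1-\tau_Ee')\,t'&=\tau_x,\\
(1-\tau_Ee')\,t''&=\tau_{xx}+2\tau_{xE}\,e't'+\tau_{EE}(e't')^2+\tau_E\,e''t'^2 .
\end{align*}
Hence $|t'|\leq C/V$ and $|t''|\leq C/V^2$. The function $\mathcal E(x)=e(t(x))$ thus satisfies $|\mathcal E^{(r)}|\leq C\eps\mu^3V^{-r}$ for $r\leq2$. The arc is the graph of
$$y=\frac{2\mathcal E}{V+\sqrt{V^2+2\mathcal E}} .$$
The denominator is comparable to $V$, and its first two derivatives are $O(1)$ and $O(1/V)$. Therefore
$$|y^{(r)}|\leq C\eps\,\mu^3V^{-r-1}\leq C\eps\qquad(r=0,1,2).$$
The coordinates were fixed before $\eps$, so the whole new curve is $C\eps$-close to $\Gamma$ in $C^2$.
\end{proof}

\subsection{Changing the rotation number}

\begin{prop}\label{Popen}
Let $(f,\Gamma)$ be one of the prepared pairs given by proposition \ref{Pwave}, of type $p/q$. Let $W$ be a compact neighborhood of $\Gamma$ that contains no other invariant curve. There are twist maps $f_k\to f$ such that:
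\begin{enumerate}
\item $(f_k,\Gamma)$ is a plateau pair with $\Delta>0$, whose type is larger than $p/q$;
\item $\Gamma$ is the only invariant curve of $f_k$ contained in $W$.
\end{enumerate}
\end{prop}

\begin{proof}
We open the plateau, with $c=c_-$ and $c'=c_+$. Since $Z_\mu(0)$ is continuous in $\mu$ and tends to infinity, we can choose $\mu_k\to0$ such that
$$M-Z_{\mu_k}(0)=N-n_k,\qquad n_k\in\Z,\quad n_k\to+\infty .$$
Let $f_k$ be the resulting map, and let $F_k$ and $B_k$ correspond to $F$ and $B$.

In the chart at $c_+$, the map $F_k$ is the unit translation, and $B_k$ is (\ref{E4}) followed by (\ref{E5}). We put $J=\Lambda E/\mu_k^3$, and we call $R_k$ the expression of $F_k^{n_k}B_k$ in the coordinates $(t,J)$. By (\ref{E4}) and (\ref{E6}),
$$R_k\to\Mc_N\quad\text{in }C^\infty_{\rm loc},\qquad R_k(t,0)=(N(t),0).$$

1) The map $F_k$ has no fixed point on $\Gamma$, so $t$ extends to a smooth coordinate on the whole lift of $\Gamma$. Let $p^*/q^*$ be the type of $N$. The element $(F_k^{n_k}B_k)^{q^*}F_k^{-p^*}$ is primitive in the group generated by $f_k$ and $T$. For large $k$, it is therefore $T^{-p'}f_k^{q'}$ with $p'$ and $q'>0$ coprime. In the coordinate $t$ it acts as $N^{q^*}-p^*$. So $(f_k,\Gamma)$ is a plateau pair of type $p'/q'$, with $\Delta=\Delta(N)>0$. We have $p'/q'>p/q$ because $F_k$ moves every point of $\Gamma$ forward.

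2) Let $C_k\subset W$ be an invariant curve of $f_k$. By (A), $C_k\to\Gamma$. The pair $(f,\Gamma)$ has $\Delta=\osc\log N'>0$, so proposition \ref{Pobs} applies. Crossing an opened plateau takes $\asymp1/\mu_k$ steps of length $\asymp\mu_k$, whence $\Sigma_k\geq c\mu_k^{-3}$. It follows that $E=O(\mu_k^3)$ on the part of $C_k$ that lies over a fixed compact portion of the gap of $c_+$.

Modulo $F_k$, this part of $C_k$ is an essential simple closed curve in a fixed annulus $\{|J|\leq C\}$, and it is invariant under $R_k$. The map $R_k$ is exact symplectic, since it preserves the zero section. Cutting off its generating function outside a larger annulus, we may regard it as a twist map that tends to $\Mc_N$. By the choice of $N$ and corollary \ref{Cstab}, the closed curve is the zero section for large $k$. So $C_k$ contains a fundamental arc of $\Gamma$ for $F_k$, and $C_k=\Gamma$.
\end{proof}

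\subsection{End of the construction}

By lemma \ref{Ldense}, the induced map of $(f_0,\Gamma_0)$ becomes a plateau diffeomorphism with $\Delta>0$ after composition with the time-one map of a small vector field $X_t$. The Hamiltonian $X_t(x)\eta$, cut off away from $\Gamma_0$, gives a small perturbation $f_1$ of $f_0$ that induces this diffeomorphism on $\Gamma_1=\Gamma_0$. Corollary \ref{Cstab} provides a compact neighborhood $W$ of $\Gamma_1$ that contains no other invariant curve of $f_1$.

We now apply repeatedly proposition \ref{Pwave}, corollary \ref{Cstab} and proposition \ref{Popen}. We obtain plateau pairs $(f_n,\Gamma_n)$ with $\Delta>0$ and strictly increasing types $p_n/q_n$, such that $\Gamma_n$ is the only invariant curve of $f_n$ in $W$. By (A), $f_n$ has a neighborhood $\mathcal O_n$ such that, for every map in $\mathcal O_n$, all the invariant curves contained in $W$ are $1/n$-close to $\Gamma_n$.

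Each pair can be taken arbitrarily close to the previous one in $C^\infty\times C^2$. We can therefore ensure that:
\begin{enumerate}
\item[$\bullet$] $f_n$ converges in $C^\infty$ to a twist map $f$ that is close to $f_0$ and belongs to every $\mathcal O_n$;
\item[$\bullet$] $\Gamma_n$ converges in $C^2$ to a graph $\Gamma$ that is close to $\Gamma_0$ and interior to $W$;
\item[$\bullet$] $\omega=\lim p_n/q_n$ satisfies $0<\omega-p_n/q_n<q_n^{-n}$ for all $n$.
\end{enumerate}
Then $\Gamma$ is invariant under $f$, its rotation number $\omega$ is irrational, and it is the only invariant curve contained in $W$.

If other invariant curves came arbitrarily close to $\Gamma$, a subsequence would converge to an invariant curve meeting $\Gamma$. By (A) this limit would be $\Gamma$, so these curves would eventually lie in $W$, which is impossible. Theorem \ref{T1} is proved.\qed

\section{The case of $C^{2+\alpha}$ curves: proof of theorem \ref{T2}}\label{S5}

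We may assume $\alpha<1$. The induced map $g$ is a $C^{2+\alpha}$ diffeomorphism with irrational rotation number $\omega$. We will show that suitably rescaled return maps converge in $C^\infty$ to an integrable twist map, although $\Gamma$ has only $2+\alpha$ derivatives.

\subsection{Choice of the scale}

Let $p_n/q_n$ be the convergents of $\omega$. We write $p/q=p_n/q_n$ and $p'/q'=p_{n-1}/q_{n-1}$, and $n$ tends to infinity with the parity for which $q'\omega>p'$. The function $d(x)=g^{q'}(x)-p'-x$ is positive, and it tends uniformly to $0$ by Denjoy's theorem. For every $x$, the first $q$ iterates of $[x,x+d(x)]$ have disjoint interiors in $\T$.

Let $x_0$ be a point where $d$ is {\em minimal}. We use the notations of section \ref{S2} with
$$\delta_0=d(x_0),\qquad A=\Big(\sum_{0\leq j<q}\delta_j^{-2}\Big)^{-1}.$$
Then $\delta_j=d(x_j)$ and $q\delta_0\leq1$, so that
\begin{equation}\label{E8}
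\delta_j\geq\delta_0,\qquad\sum_{0\leq j<q}\delta_j\leq1,\qquad\delta_0^3\leq A\leq\delta_0^2,\qquad s_q\asymp1 .
\end{equation}

\begin{lem}\label{Ldist}
For every integer $L\geq1$, we have $\max_{0\leq j\leq q}\|\phi_j-\Id\|_{C^2([-L,L])}\to0$.
\end{lem}

\begin{proof}
The interval $|x-x_0|\leq L\delta_0$ is covered by $2L$ intervals of the form $[x,x+d(x)]$. Its first $q$ iterates thus have total length at most $2L$, and $\delta_0Dg^i\asymp\delta_i$ on it for $i\leq q$.

For $x=x_0+\delta_0u$ in this interval and $j\leq q$, let $\nu$ be the measure with mass $\delta_0Dg^i(x)$ at $g^i(x)$, for $0\leq i<j$. Its total mass is bounded. For every continuous $\varphi$, the sum $\int(\varphi\circ g\cdot g'-\varphi)\,d\nu$ telescopes and tends to $0$. By (C), every limit of such measures is a multiple of Lebesgue measure. Since $g''/g'$ is continuous with zero mean,
$$\frac{\phi_j''(u)}{\phi_j'(u)}=\int\frac{g''}{g'}\,d\nu\longrightarrow0$$
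uniformly in $j$ and $u$. Finally, $\phi_j(0)=0$ and $\phi_j(1)=1$.
\end{proof}

Lemma \ref{Lshear} therefore applies up to time $q$, for every large $L$, with $\eps\to0$.

In the coordinate $\Theta$ of the initial chart, $g^{q'}-p'$ reads $1+(\delta_{q'}/\delta_0)\phi_{q'}(\Theta)$. This is at least $\Theta+1$, by the choice of $x_0$. Taking $\Theta=\pm1$, we get $\delta_{q'}/\delta_0\to1$. Hence $d(x_0+\delta_0\Theta)/\delta_0\to1$ locally uniformly. The point $x_q-p$ lies between $x_0$ and its preimage under $g^{q'}-p'$. After passing to a subsequence we thus have
\begin{equation}\label{E9}
\frac{\delta_{q'}}{\delta_0}\to1,\quad\frac{\delta_q}{\delta_0}\to1,\quad\frac{x_q-p-x_0}{\delta_0}\to-\beta,\quad s_{q'}\to\sigma',\quad s_q\to\sigma,
\end{equation}
with $0\leq\beta\leq1$, $0\leq\sigma'\leq\sigma$ and $\sigma>0$.

\subsection{Smooth arcs that shadow the curve}

The charts of section \ref{S2} are no smoother than $\Gamma$. To get smooth ones, we replace $\Gamma$ by the iterates of a parabola. Let $P_j$ be the Taylor polynomial of degree $2$ of $\gamma$ at $x_j$. We fix $L$ large and $m\geq3$. The constants may depend on $L$ and $m$, but not on $n$ or $j$.

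\begin{prop}\label{Parcs}
For $n$ large and $0\leq j\leq q$, the image under $f^j$ of the graph of $P_0$ over $|x-x_0|\leq L\delta_0$ is the graph of a smooth function $\gamma_j$. The ends of its domain are $x_j\pm(L+o(1))\delta_j$, and
\begin{equation}\label{E10}
|\gamma_j-\gamma|\leq C\,\delta_0^{3+\alpha}/\delta_j ,
\end{equation}
\begin{equation}\label{E11}
|D^r(\gamma_j-P_j)|\leq\delta_j^{2-r}\qquad(0\leq r\leq m).
\end{equation}
\end{prop}

\begin{proof}
In the initial chart, the parabola lies in $|J|\leq C\delta_0^{3+\alpha}/A$, and this bound tends to $0$ by (\ref{E8}). Lemma \ref{Lshear} locates the ends of its iterates, and shows that their height is bounded as in (\ref{E10}). As $\delta_0\leq\delta_j$, we have
\begin{equation}\label{E12}
|\gamma_j-P_j|\leq C\delta_j^{2+\alpha}
\end{equation}
as soon as the $j$-th iterate is a graph.

We argue by induction. Assume that $\gamma_0,\dots,\gamma_j$ exist and satisfy (\ref{E11}), with $j<q$. Write $f=(X,Y)$ and $g_i(x)=X(x,\gamma_i(x))$. For $i\leq j$ we have $\gamma_i'-\gamma'=O(\delta_i)$ and $\gamma_i''=O(1)$, so $g_i'\asymp1$ and $g_i''=O(1)$. In particular the next iterate is a graph $\gamma_{j+1}$. Put $\xi_i(u)=g_{i-1}\circ\dots\circ g_0(x_0+\delta_0u)$. These maps have bounded distortion by (\ref{E8}), so $\xi_i'\asymp\delta_i$ for $i\leq j+1$.

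Fix an integer $k\geq8m/\alpha$. We start from
$$\gamma_{i+1}'\circ g_i=\frac{Y_x+Y_y\gamma_i'}{X_x+X_y\gamma_i'} .$$
We differentiate $k-1$ times, dividing each time by $g_i'$, and we use $\det Df=1$. We get
\begin{equation}\label{E13}
\gamma_{i+1}^{(k)}\circ g_i=\frac{\gamma_i^{(k)}}{(g_i')^{k+1}}+Q_i .
\end{equation}
By induction on $k$, the term $Q_i$ is a sum of monomials $\prod_l\gamma_i^{(k_l)}$ with $2\leq k_l\leq k-1$ and $\sum_l(k_l-1)\leq k-1$. Their coefficients are smooth functions of $(x,\gamma_i,\gamma_i')$, bounded here. In every monomial, $\sum_l(k_l-2)\leq k-3$.

Put $\Nc_{i,r}=\delta_i^{r-2}\sup|\gamma_i^{(r)}|$. Since $\Nc_{i,2}\leq C$, the Landau--Kolmogorov inequality gives $\Nc_{i,r}\leq C(1+\Nc_{i,k})^{(r-2)/(k-2)}$ for $2\leq r\leq k$. Hence
$$|Q_i|\leq C\delta_i^{3-k}(1+\Nc_{i,k}).$$
Now let
$$W_i=\sup\big(|\gamma_i^{(k)}\circ\xi_i|\,(\xi_i')^{k+1}\big)\asymp\delta_i^3\Nc_{i,k}.$$
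Multiplying (\ref{E13}), evaluated at $\xi_i$, by $(\xi_{i+1}')^{k+1}$, we obtain
$$W_{i+1}\leq(1+C\delta_i)W_i+C\delta_i^4 .$$
As $W_0=0$ and $\sum\delta_i\leq1$, we conclude that $W_{j+1}\leq C$.

Write $\delta=\delta_{j+1}$ and $\rho(\Theta)=\delta^{-2}(\gamma_{j+1}-P_{j+1})(x_{j+1}+\delta\Theta)$. We have just proved $|D^k\rho|\leq C\delta^{-3}$, with an exponent that does not depend on $k$. By (\ref{E12}), $|\rho|\leq C\delta^\alpha$. Interpolating again, for $r\leq m$:
$$|D^r\rho|\leq C\delta^{\alpha-(3+\alpha)r/k}\leq C\delta^{\alpha/2}.$$
This is less than $1$ for $n$ large, independently of $j$, and the induction is complete.
\end{proof}

\subsection{Convergence of the return maps}

We now use the smooth charts
$$\Psi_j(\Theta,J)=\big(x_j+\delta_j\Theta,\ \gamma_j(x_j+\delta_j\Theta)+AJ/\delta_j\big).$$
Since $\gamma_0=P_0$, the chart $\Psi_0$ is a diffeomorphism of $\R^2$ with constant Jacobian. So
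$$\Fc_n=\Psi_0^{-1}T^{-p'}f^{q'}\Psi_0\qquad\text{and}\qquad\Gc_n=\Psi_0^{-1}T^{-p}f^{q}\Psi_0$$
are commuting area-preserving diffeomorphisms of $\R^2$.

\begin{prop}\label{Pconv}
In $C^\infty_{\rm loc}(\R^2)$, we have
$$\Fc_n(\Theta,J)\to(\Theta+1+\sigma'J,\ J),\qquad\Gc_n(\Theta,J)\to(\Theta-\beta+\sigma J,\ J).$$
\end{prop}

\begin{proof}
Fix a square and an integer $m\geq3$, and take $L$ large. By (\ref{E8}) and (\ref{E10}), $\Psi_j$ differs from the $j$-th chart of section \ref{S2} by $o(1)$ in the coordinate $J$. By lemma \ref{Lshear}, we have on the square, uniformly in $j\leq q$,
\begin{equation}\label{E14}
\Psi_j^{-1}f^j\Psi_0(\Theta,J)=(\Theta+s_jJ,\ J)+o(1).
\end{equation}

The one-step map $\Psi_{j+1}^{-1}f\Psi_j$ is given by
\begin{align*}
\Theta'&=\frac{g_j(x)-x_{j+1}}{\delta_{j+1}}+\frac{AJ}{\delta_j\delta_{j+1}}\int_0^1X_y\,ds,\\
J'&=\frac{\delta_{j+1}}{\delta_j}\,J\int_0^1\big(Y_y-\gamma_{j+1}'(X)X_y\big)\,ds .
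\end{align*}
Here $x=x_j+\delta_j\Theta$, and the integrands are evaluated at $(x,\gamma_j(x)+sAJ/\delta_j)$. We regard everything as a function of $(\Theta,J)$. By (\ref{E11}) and $A\leq\delta_j^2$, the following hold in the $C^{m-1}$ norm:
\begin{enumerate}
\item[--] the point of evaluation is $(x_j,\gamma(x_j))+O(\delta_j)$;
\item[--] $\gamma_{j+1}'(X)=\gamma'(x_{j+1})+O(\delta_j)$;
\item[--] the first term of $\Theta'$ is $\Theta+O(\delta_j)$.
\end{enumerate}
At $(x_j,\gamma(x_j))$ we have $Y_y-\gamma'(x_{j+1})X_y=1/g'(x_j)=\delta_j/\delta_{j+1}+O(\delta_j)$. So the one-step map is $\Id+O(\tau_j+\delta_j)$ in $C^{m-1}$, on a fixed square that contains the orbits (\ref{E14}). The sum of these errors is bounded. The chain rule and Gronwall's inequality, applied to one order of derivation after another, show that the maps (\ref{E14}) are bounded in $C^{m-1}$.

It remains to return to the chart $\Psi_0$. We have
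$$\Psi_0^{-1}T^{-p}\Psi_q(\Theta,J)=\Big(\frac{x_q-p-x_0}{\delta_0}+\frac{\delta_q}{\delta_0}\Theta,\ \ \frac{\delta_0}{\delta_q}J+r_n(\Theta)\Big),$$
$$r_n(\Theta)=\frac{\delta_0}A\big(\gamma_q(x_q+\delta_q\Theta)-P_0(x_q-p+\delta_q\Theta)\big).$$
By (\ref{E10}), $r_n=O(\delta_0^{3+\alpha}/A)\to0$. By (\ref{E11}), its derivatives of orders $2$ to $m$ are $O(\delta_0^3/A)=O(1)$. The same estimates hold for $p'$ and $q'$.

Thus $\Fc_n$ and $\Gc_n$ are bounded in $C^{m-1}$ on the square. By (\ref{E9}) and (\ref{E14}), they converge uniformly to the stated limits. Since $m$ is arbitrary, they converge in $C^\infty$.
\end{proof}

\subsection{Construction of the KAM curves}

Let $U(\theta,J)=(\theta+1,J)$ and fix $0<c<1/(4\sigma)$. On the strip $|J|\leq2c$, the map $\Xi(\theta,J)=((1+\sigma'J)\theta,J)$ conjugates $U$ to the limit of $\Fc_n$. So $E_n=\Xi^{-1}\Fc_n\Xi U^{-1}$ tends to the identity.

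Let $\chi(\theta)$ be smooth, equal to $0$ for $\theta\leq\frac14$ and to $1$ for $\theta\geq\frac34$. For $-\frac14\leq\theta\leq\frac54$ we put
$$\Xi_n=\Xi\circ\big(\Id+\chi\cdot(E_n-\Id)\big).$$
Then $\Xi_nU=\Fc_n\Xi_n$ for $|\theta|\leq\frac14$. This relation extends $\Xi_n$ to a local diffeomorphism defined on the whole strip, and $\Xi_n\to\Xi$ in $C^\infty_{\rm loc}$.

On $[-2,2]\times[-c,c]$, the map $\Rc_n=\Xi_n^{-1}\Gc_n\Xi_n$ is well defined and commutes with $U$. We extend it periodically; the relation $\Xi_n\Rc_n=\Gc_n\Xi_n$ persists. On the annulus $\T\times[-c,c]$ we have, in $C^\infty$,
$$\Rc_n(\theta,J)\to(\theta+\varrho(J),J),\qquad\varrho(J)=\frac{\sigma J-\beta}{1+\sigma'J},\qquad\varrho'(J)=\frac{\sigma+\beta\sigma'}{(1+\sigma'J)^2}>0 .$$
The map $\Rc_n$ preserves the area form $\Xi_n^*(d\Theta\wedge dJ)$. It also preserves the essential curve defined by $\Gamma$, which tends to $\{J=0\}$. Hence every essential curve meets its image.

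Choose $J_0\in\,]0,c[$ such that $\varrho_0=\varrho(J_0)$ is of constant type. For large $n$, (D) gives an invariant curve of $\Rc_n$ near $\{J=J_0\}$. We compose its linearizing parametrization with $\Psi_0\Xi_n$, and we obtain a $C^\infty$ immersion $z:\R\to\R^2$ such that
$$T^{-p'}f^{q'}z(s)=z(s+1),\qquad T^{-p}f^{q}z(s)=z(s+\varrho_0).$$
Since $pq'-p'q=\pm1$, it follows that
$$Tz(s)=z(s+l),\qquad fz(s)=z(s+l'),$$
where $(l,l')$ is the image of $(1,\varrho_0)$ under a matrix of $GL_2(\Z)$. So $l\neq0$ and $l'/l$ is of constant type.

The immersion $z$ thus defines a closed curve $\R/l\Z\to\A$ that turns once around the annulus. This curve is embedded. Indeed, if $s_1$ and $s_2$ have the same image, then $s_2-s_1$ is a period of the curve, by minimality of the translation by $l'$. As the curve turns only once, $s_2-s_1\in l\Z$. By (A) the curve is a Lipschitz graph, hence a smooth graph, and it is a KAM curve.

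This KAM curve has a point strictly above $\Gamma$, whose distance to $\Gamma$ tends to $0$ as $n\to\infty$. By (A), it lies strictly above $\Gamma$ and converges uniformly to $\Gamma$. Choosing $J_0\in\,]-c,0[$ gives KAM curves below $\Gamma$ in the same way. Every component of the complement of the invariant curves is separated from $\Gamma$ by one of these curves. Theorem \ref{T2} is proved.\qed

\begin{thebibliography}{99}
\bibitem{AK} D.~V.~Anosov, A.~B.~Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, {\em Trans. Moscow Math. Soc.} 23 (1970).
\bibitem{Ar09} M.-C.~Arnaud, Three results on the regularity of the curves that are invariant by an exact symplectic twist map, {\em Publ. Math. IH\'ES} 109 (2009), 1--17.
\bibitem{Ar14} M.-C.~Arnaud, Boundaries of instability zones for symplectic twist maps, {\em J. Inst. Math. Jussieu} 13 (2014), 19--41.
\bibitem{Ar15} M.-C.~Arnaud, Hyperbolicity for conservative twist maps of the 2-dimensional annulus, arXiv:1507.02905.
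\bibitem{AF} A.~Avila, B.~Fayad, Non-differentiable irrational curves for $C^1$ twist map, {\em Ergodic Theory Dynam. Systems} 42 (2022), 491--499.
\bibitem{Bi1} G.~D.~Birkhoff, Surface transformations and their dynamical applications, {\em Acta Math.} 43 (1920), 1--119.
\bibitem{Bi2} G.~D.~Birkhoff, Sur l'existence de r\'egions d'instabilit\'e en dynamique, {\em Ann. Inst. H. Poincar\'e} 2 (1932), 369--386.
\bibitem{DY} R.~Douady, J.-C.~Yoccoz, Nombre de rotation des diff\'eomorphismes du cercle et mesures automorphes, {\em Regul. Chaotic Dyn.} 4 (1999).
\bibitem{FK} B.~Fayad, R.~Krikorian, Herman's last geometric theorem, {\em Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009), 193--219.
\bibitem{He79} M.~Herman, Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations, {\em Publ. Math. IH\'ES} 49 (1979), 5--233.
\bibitem{He83} M.~Herman, {\em Sur les courbes invariantes par les diff\'eomorphismes de l'anneau}, vol.~1, Ast\'erisque 103--104 (1983).
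\bibitem{KK} A.~Katok, R.~Krikorian, On the accumulation of separatrices by invariant circles, arXiv:2109.10137.
\bibitem{KW} D.~Kong, L.~Wang, Quantitative accumulation of invariant circles near a non-splitting separatrix, arXiv:2611.16616.
\bibitem{Mac} R.~S.~MacKay, {\em Renormalisation in area-preserving maps}, World Scientific, 1993.
\bibitem{MP} R.~S.~MacKay, I.~C.~Percival, Converse KAM: theory and practice, {\em Comm. Math. Phys.} 98 (1985), 469--512.
\bibitem{MM} S.~Marvizi, R.~Melrose, Spectral invariants of convex planar regions, {\em J. Differential Geom.} 17 (1982), 475--502.
\bibitem{Mo} J.~Moser, On invariant curves of area-preserving mappings of an annulus, {\em Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II} (1962), 1--20.
\bibitem{Wa} L.~Wang, Nondifferentiability on irrational invariant graphs of smooth area-preserving twist maps, arXiv:2611.16294.
\bibitem{Yo84} J.-C.~Yoccoz, Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition diophantienne, {\em Ann. Sci. \'Ec. Norm. Sup\'er.} 17 (1984), 333--359.
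\bibitem{Yo95} J.-C.~Yoccoz, Centralisateurs et conjugaison diff\'erentiable des diff\'eomorphismes du cercle, {\em Ast\'erisque} 231 (1995), 89--242.
\end{thebibliography}

\end{document}
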